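# An oracle relative to which UP = NP and the polynomial hierarchy is infinite

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an oracle relative to which UP = NP and the polynomial hierarchy is infinite, answering a question open since the 1990s. More generally, the levels of the hierarchy that have unambiguous witnesses can be prescribed arbitrarily, with the hierarchy either infinite or collapsing at a chosen level. The main tool is a switching theorem that simplifies any constant number of nested DNFs with one random restriction, provided each DNF publishes its value at a random address. The proof is self-contained.

## 1. Introduction

Valiant's class UP [Val76] consists of the NP languages that have a verifier accepting at most one witness per input. Does UP = NP imply that the polynomial hierarchy PH collapses?

### Previous results

For the analogous question about functions, the answer is yes: if every multivalued NP function has a single-valued refinement, then PH collapses [HNOS96]. For languages, neither a proof nor a relativized counterexample was known.

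An oracle with UP = NP and PH infinite is asked for in the open-problem surveys [HRZ95, For21]. Carleton et al. [C+26] record the problem as open in June 2026, as an obstacle to deriving structural consequences from collapses of ambiguity-bounded classes. They also record a question of Sheu and Long [SL96]: can UP reach the high hierarchy while PH is infinite?

To our knowledge, the strongest separation in PH known to be compatible with UP = NP was NP ≠ coNP. Fortnow [For03] notes that such an oracle exists, and poses even UP = NP with $\Sigma_2^p\ne\Pi_2^p$ as an open problem.

Without the requirement UP = NP, oracles can make PH infinite [Yao85, Hås86] or give it any finite length [Ko89]. Spakowski and Tripathi [ST07] proved analogous results for the unambiguous hierarchies. An infinite PH is also compatible with the weaker inclusion NP ⊆ SPP [For99].

### New results

**Theorem 1.** *There is an oracle relative to which* UP = NP *and the polynomial hierarchy is infinite.*

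We prove a more general theorem. Write $\Sigma_k$ for $\Sigma_k^p$. The unambiguous alternation hierarchy [LR94] starts with $\mathrm{AU}\Sigma_0=\mathrm P$. A language $A$ is in $\mathrm{AU}\Sigma_k$ if there are $A'\in\mathrm{AU}\Sigma_{k-1}$ and a polynomial $q$ such that

$$\#\{\xi\in\{0,1\}^{q(|x|)}:(x,\xi)\notin A'\}=\begin{cases}1&x\in A,\\0&x\notin A.\end{cases}$$

These classes are closed under polynomial-time many-one reductions, by padding witnesses. We have $\mathrm{AU}\Sigma_1=\mathrm{UP}$ and $\mathrm{AU}\Sigma_k\subseteq\mathrm{UP}^{\Sigma_{k-1}}\subseteq\Sigma_k$. As usual, relativized PSPACE machines ask queries of polynomial length.

**Theorem 2.** *Let $d\in\{1,2,\dots\}\cup\{\infty\}$, and let $I$ be any set of positive integers smaller than $d$. There is an oracle relative to which:*

- *(a) $\mathrm{AU}\Sigma_k=\Sigma_k$ for every $k\in I$;*
- *(b) $\mathrm{UP}^{\Sigma_{k-1}}\ne\Sigma_k$ for every $k\notin I$ with $1\le k<d$;*
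- *(c) $\mathrm P^{\Sigma_{k-1}}\ne\Sigma_k$ for every integer $k$ with $1\le k\le d$;*
- *(d) if $d<\infty$, then $\mathrm{AU}\Sigma_d=\mathrm{PSPACE}$.*

Theorem 2 has the following consequences.

1. Taking $d=\infty$ and $I=\{1,2,\dots\}$ gives Theorem 1. In this world PH is infinite and coincides *level by level* with the unambiguous hierarchy.
2. In the same world UP contains NP-complete sets, which are high. This answers the question of Sheu and Long.
3. All the ambiguity-bounded classes $\mathrm{UP}_{\le f(n)}$ coincide there. So no relativizing proof derives a collapse of PH from equalities among them.
4. The statements $\mathrm{UP}^{\Sigma_{k-1}}=\Sigma_k$, for $k\ge1$, can take any pattern of truth values. For example, $I=\{1\}$ and $d=\infty$ give $\mathrm{UP}=\mathrm{NP}$ but $\mathrm{UP}^{\mathrm{UP}}\ne\mathrm{NP}^{\mathrm{NP}}$.
5. UP = NP is compatible with PH collapsing at exactly level $d$, for every $d\geq1$.

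### The idea

To make UP = NP, give each NP statement an exponentially long block of the oracle. The block is all zeros if the statement is false. It contains a single 1, at a random position, if the statement is true.

The difficulty is that the coded statements query the codes of shorter statements. Naively each layer of codes costs an alternation, and the number of relevant layers grows with the exponent of a machine's running time.

However, reading a 1 in a block can be replaced by guessing a witness for the coded statement, which costs no alternation. Reading a 0 depends on the coded statement only if the query hits the random position. Such hits do occur, because there are exponentially many computation paths. We show that polynomially many coded statements account for all the hits that matter. We find these statements from the top layer down, which preserves the independence needed in each layer.

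The proof builds on three classical ideas:

- layered coding into Sipser-type trees [Sip83, Ko89];
- Razborov's encoding proof of Håstad's switching lemma [Raz95];
- the conversion of certificates into decision trees [BI87, HH90, Tar89].

## 2. The oracle

Fix $d$ and $I$. We define a distribution on oracles $O$ and show that Theorem 2 holds with positive probability.

A $\Sigma_k$ machine computes a predicate

$$\exists\xi_1\neg\,\exists\xi_2\neg\cdots\exists\xi_k\neg\,R^O(x,\xi_1,\dots,\xi_k),$$

where a polynomial bounds the lengths of the $\xi_j$ and the running time of the deterministic machine $R$.

Let $M_1,M_2,\dots$ list all clocked $\Sigma_k$ machines with $k\in I$. Such a machine is assigned *height* $k$. If $d<\infty$, the list also includes all polynomial-space machines, with height $d$. Let $k_e$ be the height of $M_e$ and $q_e$ its polynomial bound. In particular, $q_e$ bounds its query lengths.

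### A forest of strings

For $\ell\ge2$ put $m_\ell=2^{2^\ell}$, so that $m_{\ell+1}=m_\ell^2$. *Layer* $\ell$ is a forest whose roots are the following strings, padded with zeros to length $m_\ell$.

- **Coding roots.** The string $1^\ell01^e0x1$ is a root of height $k_e$, provided it has length at most $m_\ell$, $k_e\le\ell$, and $q_e(|x|)<m_\ell$.
- **Test roots.** For $1\le k\le\ell$ and $a\in\{1,2\}$, the string $1^\ell001^{2k+a}$ is a root $\theta_{\ell,k,a}$ of height $k$.

A node $u$ of positive height has children $u\xi$, for $\xi\in\{0,1\}^{7|u|}$, of height one less. Nodes of height 0 are leaves.

Distinct nodes are distinct strings, and nodes and their heights are recognizable in polynomial time. Nodes in layer $\ell$ have lengths between $m_\ell$ and $8^\ell m_\ell\le m_\ell^3$.

### Random choices

Make the following choices independently.

- Each test root $\theta_{\ell,k,a}$ gets a fair *coin* $b_{\ell,k,a}$.
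- Each non-root $u$ is marked *live* with probability $2^{-|u|/8}$, and *dead* otherwise.
- Each non-leaf $u$ gets an *index* $j(u)$. It is 0 with probability $2^{-2|u|}$, and otherwise uniform in $\{1,\dots,2^{3|u|}\}$.

The *pointer* $r(u)$ is the $j(u)$-th live child of $u$. If $j(u)=0$ or there are too few live children, then $r(u)=\bot$. Conditional on any choice of marks, every child $c$ of $u$ satisfies

$$\Pr[r(u)=c]\le2^{-3|u|}\le2^{-|u|}\Pr[r(u)=\bot].\tag{1}$$

The outcome $\bot$ is thus much likelier than any particular child, which the switching argument needs. It is also rare enough that it will usually occur nowhere.

### Values

Define values $v(u)\in\{0,1\}$, and the oracle, one layer at a time.

The value of a test root is its coin. The value of the coding root for $(e,x)$ is the answer of $M_e^O$ on $x$. For a child $c$ of a node $u$, put

$$z_c=[\,r(u)=c\text{ and }v(u)=1\,],\qquad v(c)=1-z_c.\tag{2}$$

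Let $O$ be the set of leaves $c$ with $z_c=1$.

This is well defined, since a computation coded in layer $\ell$ queries only strings shorter than $m_\ell$. Values in layer $\ell$ depend only on random choices in layers at most $\ell$. Dead nodes always have value 1.

Define the test languages

$$B_k=\{1^{m_\ell}:\ell\ge\max(k,2)\text{ and }b_{\ell,k,1}\vee b_{\ell,k,2}=1\}.$$

**Lemma 3.** *With positive probability, parts (a) and (d) of Theorem 2 hold and $B_k\in\Sigma_k^O$ for all $k\ge1$.*

*Proof.* For a non-leaf of length $\lambda$, the number of live children is binomial with mean $2^{6\lambda}$. By Chebyshev's inequality, its pointer is $\bot$ with probability at most $2^{-2\lambda}+4\cdot2^{-6\lambda}\le2^{1-2\lambda}$. There are at most $2^\lambda$ nodes of length $\lambda$, and always $\lambda\ge16$. So with probability at least $1-2^{-14}$ no pointer is $\bot$. Assume this.

By (2), a non-leaf of value 1 has exactly one child of value 0, and a non-leaf of value 0 has none. By induction on $h$, the set of nodes of height $h$ and value 1 is in $\mathrm{AU}\Sigma_h^O$.

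For fixed $e$, the first layer containing a coding root for $(e,x)$ has $m_\ell\le\operatorname{poly}(|x|)$, because $m_{\ell+1}=m_\ell^2$. Mapping $x$ to this root shows that the language of $M_e^O$ is in $\mathrm{AU}\Sigma_{k_e}^O$. This gives (a) and (d). Likewise, $B_k$ is a union of two $\mathrm{AU}\Sigma_k^O$ languages. ∎

It remains to prove lower bounds for the languages $B_k$.

## 3. A switching theorem for nested DNFs

This section treats, in the abstract, the nodes of one fixed height.

A *network* is a finite set of nodes divided into layers $1,\dots,L$. Each node is either a *gate* or *free*. Each node has its own finite, possibly empty, set of children. The children are not nodes of the network. A child $c$ names a Boolean variable $z_c$ and belongs to its parent's layer. Each gate $g$ has a DNF $F_g$ in variables from strictly lower layers.

A *configuration* $\omega$ gives each node $u$ a pointer $r(u)$, which is a child of $u$ or $\bot$. It also marks each free node live or dead. We draw $\omega$ with all pointers and marks independent, and assume that

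$$\Pr[r(u)=c]\le p\Pr[r(u)=\bot],\qquad\Pr[u\text{ live}]\le p\Pr[u\text{ dead}].\tag{3}$$

The first inequality is for every node $u$ and child $c$, and the second is for every free node.

An *input* $y$ assigns a bit $y_u$ to each free node. Together $\omega$ and $y$ determine values, layer by layer:

- a dead node has $v(u)=1$;
- a live node has $v(u)=y_u$;
- a gate has $v(g)=F_g(z)$;
- a child $c$ of $u$ has $z_c=[\,r(u)=c\text{ and }v(u)=1\,]$.

We allow the input to be correlated with the configuration. A random input $y$ is *admissible* if, for every $\ell$, the layer-$\ell$ part $\omega_\ell$ is independent of the pair $(\omega_{\ne\ell},y_{<\ell})$. Here subscripts indicate layers.

**Theorem 4.** *Let $t\ge2$. Suppose a network has $L$ layers and at most $2^t$ nodes, its DNFs have width at most $t$, and $p(t+1)^L\le1/4$.*

*Then for each gate $g$ and configuration $\omega$ there is a decision tree $D_{g,\omega}$ of depth $t^{O(L^3)}$, querying only input bits in layers below $g$, such that every admissible $y$ satisfies*

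$$\Pr\big[D_{g,\omega}(y)=v(g)\text{ for all gates }g\big]\ge1-L2^{-t}.$$

*The trees depend only on the network and $\omega$.*

### 3.1 One layer

A *term* is a pair $T=(T^+,T^-)$ of disjoint sets of children. Its size is $|T^+|+|T^-|$. It is *true* if $z_c=1$ on $T^+$ and $z_c=0$ on $T^-$. A node *points into* $T$ if its pointer lies in $T^+\cup T^-$.

- $T$ is *plausible* if every $c\in T^+$ is its parent's pointer, and no dead node points into $T^-$.
- A node $u$ *blocks* $T$ if either $r(u)\in T^-$ and $v(u)=1$, or $u$ is free, $r(u)\in T^+$ and $v(u)=0$.

A set of nodes blocks $T$ if one of its members does. Plausibility depends only on $\omega$, and a term is plausible exactly when its part in each layer is. Every true term is plausible and unblocked. Note that a *gate* of value 0 never blocks a term.

We use two *modifications* of a configuration:

- *erase* the pointer of a gate or live node, changing it from a child to $\bot$;
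- *kill* a live node, marking it dead and keeping its pointer.

By (3), each modification multiplies the probability of the configuration by at least $1/p$. Neither makes an implausible term plausible.

**Lemma 5.** *Consider one layer. Fix values for its gates and a family $\mathcal T$ of terms of size at most $w$ on its children.*

*Call a configuration of the layer* bad *if, for some assignment of values to its live nodes, every plausible term in $\mathcal T$ is blocked, but no set of at most $Kw$ nodes blocks all the plausible terms. Then*

$$\Pr[\text{bad}]\le\big((1+p)^w-1\big)^K.$$

*Proof.* Order $\mathcal T$, and order the children within each term. For each bad $\omega$, fix values $v$ that witness its badness.

Put $S_0=\emptyset$. For $j=1,\dots,K$, define:

- $T_j$, the first plausible term not blocked by $S_{j-1}$;
- $S_j$, the union of $S_{j-1}$ and the set of nodes pointing into $T_j$;
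- $E_j$, the set of nodes blocking $T_j$.

The term $T_j$ exists because $|S_{j-1}|\le(j-1)w$. The set $E_j$ is nonempty and contained in $S_j\setminus S_{j-1}$. It contains no dead node, because $T_j$ is plausible.

*Encoding.* For each $j$ and each $u\in E_j$, erase the pointer of $u$ if $r(u)\in T_j^-$, and kill $u$ if $r(u)\in T_j^+$. Let $\omega^{(j)}$ be $\omega$ with these modifications applied on $E_j\cup\dots\cup E_K$. Thus $\omega^{(K+1)}=\omega$.

Let $A_j\subseteq\{1,\dots,w\}$ be the nonempty set of positions in $T_j$ of the children $r(u)$, for $u\in E_j$. We claim that $(\omega^{(1)},A_1,\dots,A_K)$ determines $\omega$.

*Decoding.* Suppose we know $\omega^{(j)}$, the set $S_{j-1}$, and the values on $S_{j-1}$. This holds for $j=1$.

The term $T_j$ is plausible under $\omega^{(j)}$. Indeed, the nodes of $E_{j+1},\dots,E_K$ lie outside $S_j$, so they do not point into $T_j$. Within $E_j$, an erased pointer was not in $T_j^+$, and a killed node does not point into $T_j^-$.

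Modifications create no plausible terms, and the nodes of $S_{j-1}$ are unmodified in $\omega^{(j)}$. Hence $T_j$ is the first term that is plausible under $\omega^{(j)}$ and not blocked by $S_{j-1}$. So we can find it.

Now $A_j$ identifies the nodes of $E_j$, their original pointers, and the modification made to each. Undoing these gives $\omega^{(j+1)}$. The nodes pointing into $T_j$ are the same under $\omega^{(j+1)}$ as under $\omega$, so we obtain $S_j$. We also obtain the values of these nodes:

- the values of gates were fixed in advance;
- a free node pointing into $T_j^-$ has value 1 exactly when it is in $E_j$;
- a free node pointing into $T_j^+$ has value 0 exactly when it is in $E_j$.

The claim follows by induction on $j$.

*Counting.* We have $\Pr[\omega]\le p^{|A_1|+\dots+|A_K|}\Pr[\omega^{(1)}]$. For fixed $A_1,\dots,A_K$, the map $\omega\mapsto\omega^{(1)}$ is injective. Therefore

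$$\Pr[\text{bad}]\le\sum_{A_1,\dots,A_K\ne\emptyset}p^{|A_1|+\dots+|A_K|}=\big((1+p)^w-1\big)^K.\qquad∎$$

The following one-round variant is needed only for Theorem 2(b).

**Lemma 6.** *Fix an ordered list of terms of size at most $w$ on the children of free nodes. The probability that the list has a plausible term, and that a live node points into the first such term, is at most $(1+p)^w-1$.*

*Proof.* Let $T$ be the first plausible term. Erase the pointers of the live nodes pointing into $T^-$, and kill the live nodes pointing into $T^+$. Then $T$ is still the first plausible term. So the new configuration and the nonempty set of affected positions in $T$ determine the old configuration. Sum as above. ∎

### 3.2 Unfolding a gate

Define the *unfoldings* of a gate $g$ by induction on its layer. Choose a term $T_0$ of $F_g$. For each $c\in T_0^+$ whose parent is a gate, choose an unfolding of that parent. Take the union of the positive sets of $T_0$ and the chosen unfoldings, and likewise the union of their negative sets. If the two unions are disjoint, they form an unfolding of $g$.

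The family of unfoldings depends only on the network. If unfoldings in lower layers have size at most $a$, those of $g$ have size at most $t(a+1)$. Hence all unfoldings have size at most

$$w:=(t+1)^L.$$

**Lemma 7.** *For every $\omega$ and $y$, we have $v(g)=1$ if and only if some unfolding of $g$ is plausible and unblocked.*

*Proof.* We first show by induction that a gate $g$ of value 1 has a true unfolding. Choose a true term $T_0$ of $F_g$. Every parent of a child in $T_0^+$ has value 1, so we can choose true unfoldings for the parents that are gates. The two unions are disjoint, since $z$ is 1 on one and 0 on the other. The resulting unfolding is true, hence plausible and unblocked.

Conversely, suppose an unfolding of $g$ is plausible and unblocked. Then so are the term $T_0$ and the unfoldings from which it was built.

Let $c\in T_0^+$ have parent $u$. Plausibility gives $r(u)=c$. If $u$ is free, then $v(u)=1$ because $u$ does not block. If $u$ is a gate, then $v(u)=1$ by induction. So $z_c=1$.

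For $c\in T_0^-$ we have $z_c=0$, since otherwise its parent would block. Thus $T_0$ is true and $v(g)=1$. ∎

### 3.3 Proof of Theorem 4

Put $s_\ell=(1+4tw)^{L-\ell}$ and $s=s_0$. Since $pw\le1/4$, we have $(1+p)^w-1\le1/2$.

**Step 1: a good event.** An *$\ell$-hint* $\sigma$ is an assignment of bits to at most $s_\ell$ nodes in layers above $\ell$. Let $\mathcal T(g,\ell,\sigma)$ consist of the layer-$\ell$ parts of those unfoldings $T$ of $g$ such that:

1. the part of $T$ in every layer other than $\ell$ is plausible;
2. no node in a layer below $\ell$ blocks $T$, using the actual values;
3. no node in the domain of $\sigma$ blocks $T$, using the values given by $\sigma$.

This family is determined by $(\omega_{\ne\ell},y_{<\ell})$, and so are the values of the gates in layer $\ell$. The actual values above layer $\ell$ may depend on $\omega_\ell$, which is why we replace them by a hint.

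By admissibility, conditioning on $(\omega_{\ne\ell},y_{<\ell})$ does not change the distribution of $\omega_\ell$. So Lemma 5 applies with $K=4ts_\ell$. The probability that $\omega_\ell$ is bad for this family and these gate values is at most $2^{-4ts_\ell}$.

The number of pairs $(g,\sigma)$ is at most

$$2^t(2^{t+1}+1)^{s_\ell}\le2^{3ts_\ell}.$$

Hence, with probability at least $1-L2^{-t}$, none of these bad events occurs in any layer. Fix such a pair $(\omega,y)$.

**Step 2: small blocking sets.** Suppose $v(g)=0$. For $\ell=L,L-1,\dots,0$, we construct a set $X_\ell$ of at most $s_\ell$ nodes in layers above $\ell$ with the following property:

> Every plausible unfolding of $g$ is blocked by $X_\ell$ or by a node in a layer at most $\ell$.

By Lemma 7 we may take $X_L=\emptyset$.

Given $X_\ell$, let $\sigma$ list the actual values on $X_\ell$. A plausible member of $\mathcal T(g,\ell,\sigma)$ comes from a plausible unfolding that is blocked neither by $X_\ell$ nor below layer $\ell$. It is therefore blocked in layer $\ell$.

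Since $\omega_\ell$ is not bad, some set of at most $4ts_\ell w$ nodes in layer $\ell$ blocks all plausible members of the family. Add these nodes to $X_\ell$ to obtain $X_{\ell-1}$. It has the required size and property.

In the end, $X_0$ blocks every plausible unfolding of $g$. Only nodes in layers below $g$ can block these unfoldings, so we discard any others.

**Step 3: small certificates.** Keep $\omega$ fixed. Every gate $g$ has a set of at most $s$ nodes in lower layers whose values force its own. That is, any input $y'$ that gives those nodes the same values as $y$ also gives $g$ the same value.

- If $v(g)=0$, take $X_0$. Under $y'$ all plausible unfoldings remain blocked, so Lemma 7 applies.
- If $v(g)=1$, take the parents of the children in a true term of $F_g$.

The value of a free node is forced by one input bit. By induction on layers, the Boolean function taking an input to the value of $g$ has a certificate of size at most $C:=s^L$ at $y$. Here a certificate is a partial input, consistent with $y$, that forces the function's value.

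**Step 4: decision trees.** Every Boolean function has a decision tree of depth at most $C^2$ that is correct on all inputs having a certificate of size at most $C$. We recall the standard argument.

Repeat the following $C$ times: choose a 1-certificate of size at most $C$ consistent with the answers so far, if there is one, and query all its variables. At the end, output 1 exactly when some 1-certificate of size at most $C$ is still consistent.

An input with a small 1-certificate is accepted. Suppose instead that the input has a 0-certificate $\beta$ of size at most $C$. Each chosen 1-certificate conflicts with $\beta$ on some variable. That variable has not yet been queried, since both certificates agree with the earlier answers. So either the small 1-certificates run out, or all of $\beta$ is read within $C$ rounds. In both cases the output is 0.

For every $\omega$, let $D_{g,\omega}$ be this tree for the value of $g$, viewed as a function of the input bits below $g$. Its depth is at most $s^{2L}=t^{O(L^3)}$. By Step 3, all these trees are correct on the event of Step 1. ∎

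## 4. The separations

Fix an integer $k$ with $1\le k\le d$. Fix a $\Sigma_{k-1}$ machine, defining a language $A^O$, and a polynomial-time machine $V$ with oracle $A^O$. We need not give $V$ separate access to $O$, since $O$ can be joined into $A^O$. We consider two cases.

- **Case (c):** $V$ is deterministic.
- **Case (b):** $V$ is nondeterministic, $k<d$, and $k\notin I$.

Say that $V$ *fails* on an input if it disagrees with $B_k$ there or has more than one accepting path. We show that almost surely $V$ fails on some input.

### 4.1 Reduction to decision trees

Let $n=m_i$, with $i$ large, and consider the input $1^n$. There is a constant $L$, depending only on the two machines, such that deciding $A^O$ on all strings within the time bound of $V$ reads only strings of $O$ shorter than $m_{i+L-1}=n^{2^{L-1}}$. Call layers $i,\dots,i+L-1$ the *window*.

Fix all random choices in layers below $i$, and all coins, arbitrarily. The estimates below are uniform in what we have fixed.

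A *level-0 formula* is a decision tree of depth $\operatorname{poly}(n)$ in the variables $z_c$, where $c$ ranges over leaves in the window. A *level-$h$ formula* is a disjunction of negations of level-$(h-1)$ formulas. After substituting the fixed oracle bits, a $\Sigma_h$ computation is a level-$h$ formula.

Let $\Phi$ consist of the following formulas and all occurrences of their subformulas of levels $0,1,\dots$:

- the formula defining each coding root of height less than $k$ in the window;
- the level-$(k-1)$ formula for "$x\in A^O$", for each $x$ of length within the time bound of $V$.

The roots in the first item do not code polynomial-space machines, because $k\le d$.

Assign formulas from the first item to the layer of their root, and those from the second to the top layer of the window. Each formula reads only leaves in layers strictly below its own. Both $|\Phi|$ and the number of nodes in the window are at most $2^{\operatorname{poly}(n)}$.

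Let $\rho_h$ denote the choices in layers below $i$, together with the marks, indices and coins of the window's nodes of height at most $h$.

**Lemma 8.** *Let $0\le h\le k-1$. Each level-$h$ formula $\varphi\in\Phi$ has a decision tree $D_\varphi$ of depth $\operatorname{poly}(n)$ such that:*

1. *$D_\varphi$ is determined by $\rho_h$;*
2. *it queries only variables $z_c$, where $c$ is a non-root of height $h$ in the window, in a layer below that of $\varphi$;*
3. *with probability $1-o(1)$, all these trees output the actual values of their formulas.*

*Proof.* For $h=0$, use the formulas themselves.

For $h\ge1$, condition on any value of $\rho_{h-1}$. For a level-$h$ formula $\varphi=\bigvee_\psi\neg\psi$, let $F_\varphi$ be the DNF whose terms are the rejecting branches of the trees $D_\psi$. It has width $\operatorname{poly}(n)$.

Form a network from the window's nodes of height $h$, with their children, pointers and marks, as follows.

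- Non-roots are free nodes.
- A test root is a gate whose DNF is the constant given by its coin.
- A coding root with formula $\varphi$ is a gate with DNF $F_\varphi$.
- For each level-$h$ formula $\varphi\in\Phi$, add a childless gate with DNF $F_\varphi$ in the layer of $\varphi$.

Given $\rho_{h-1}$, the pointers and marks of this network are independent. They satisfy (3) with $p=2^{1-n}$, by (1) and because non-roots in the window have length at least $8n$. The numerical hypotheses of Theorem 4 therefore hold for large $n$, with some $t=\operatorname{poly}(n)\ge n$.

As input, take the actual values $y_u=v(u)$ from Section 2. This input is admissible. Indeed, $\omega_\ell$ depends only on the height-$h$ choices in layer $\ell$, whereas $\omega_{\ne\ell}$ and $y_{<\ell}$ depend only on choices in other layers.

Let $D_\varphi$ be the tree that Theorem 4 gives for the gate $\varphi$, rewritten using $y_u=1-z_u$. Its depth is polynomial because $L$ is constant. Properties 1 and 2 hold by construction.

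Whenever all level-$(h-1)$ trees are correct, induction on layers shows that the network's values are the actual values of the nodes and formulas. So some level-$h$ tree can be wrong only if a level-$(h-1)$ tree is wrong or the conclusion of Theorem 4 fails. By a union bound, the error probability increases by at most $L2^{-n}$. ∎

Substitute the trees for $h=k-1$ into $V$. For each sequence $\xi$ of nondeterministic choices, we get a decision tree $D_\xi$ of depth $\operatorname{poly}(n)$ that decides whether this path accepts. Its variables are children of nodes of height $k$. We may assume that no branch repeats a query.

### 4.2 Four worlds

Write $\theta_a=\theta_{i,k,a}$ and $b_a=b_{i,k,a}$. Varying $(b_1,b_2)$ while keeping every other random choice gives four *worlds*: 00, 01, 10 and 11. The input $1^n$ is in $B_k$ in all of them except 00.

These two coins are not part of $\rho_{k-1}$, so the trees $D_\xi$ are the same in the four worlds. By Lemma 8, with probability $1-o(1)$ they are correct in all four.

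**Lemma 9.** *With probability $1-o(1)$, the machine $V$ fails on $1^n$ in at least one world.*

*Proof.* It suffices to prove this with the trees in place of $V$. Condition on $\rho_{k-1}$, which fixes the trees. The pointers and marks at height $k$ are independent and satisfy (3) with $p=2^{1-n}$.

**Case (c).** There is a single tree. Consider its branch on which every answer is 0. By (1), each child queried on that branch is its parent's pointer with probability at most $2^{-3n}$. With probability $1-o(1)$, none of them is. The tree then follows this branch in all four worlds, so it is wrong in at least one.

**Case (b).** Now all roots of height $k$ are test roots. Order the accepting branches of all the trees, treating branches of different trees as distinct. Each branch is a term. It splits into a *root part*, on children of roots, and a *free part*, on children of non-roots.

For $a\in\{1,2\}$, let $W_a$ be the world with $b_a=1$ and $b_{3-a}=0$. Let $\pi_a$ be the first accepting branch whose root part is true in $W_a$ and whose free part is plausible. If there is no such branch, the trees wrongly reject in $W_a$.

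Each of the following events has probability $o(1)$.

- *The branch $\pi_a$ exists and a live node points into it.* Condition on the pointers of the roots and apply Lemma 6.
- *The branch $\pi_a$ exists and queries $r(\theta_{3-a})$.* In $W_a$, all children of $\theta_{3-a}$ have $z=0$, whatever its pointer is. So $\pi_a$ is independent of that pointer, and (1) applies.

Suppose that both branches exist and none of these events occurs.

The free part of $\pi_a$ is then true in all four worlds. Its positive children are pointed to by dead nodes, which always have value 1, and no node points to its negative children.

Among children of roots, only the variables at $r(\theta_1)$ and $r(\theta_2)$ can differ between worlds. They equal $b_1$ and $b_2$, respectively. Hence both $\pi_1$ and $\pi_2$ are true in world 11.

If $\pi_1\ne\pi_2$, they belong to different trees, because a tree has only one true branch. Then there are two accepting paths in world 11.

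If $\pi_1=\pi_2$, this branch queries neither $r(\theta_1)$ nor $r(\theta_2)$. It is then true in world 00, where acceptance is wrong. ∎

### 4.3 Proof of Theorem 2

The pair $(b_1,b_2)$ is uniform and independent of all other choices. So by Lemma 9, for all large $i$, and conditional on any choices in layers below $i$, the machine $V$ fails on $1^{m_i}$ with probability at least $1/4-o(1)\ge1/5$.

Whether it fails there is determined by the layers below $i+L$. Apply this bound to the successive windows starting at $i,\ i+L,\ i+2L,\dots$. The probability that $V$ survives the first $N$ of them is at most $(4/5)^N$. Thus $V$ almost surely fails somewhere.

There are countably many choices of $k$ and of the two machines. So almost surely both of the following hold relative to $O$:

- $B_k\notin\mathrm P^{\Sigma_{k-1}}$ for every integer $k$ with $1\le k\le d$;
- $B_k\notin\mathrm{UP}^{\Sigma_{k-1}}$ for every $k\notin I$ with $1\le k<d$.

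Intersecting this event with the positive-probability event of Lemma 3 gives an oracle satisfying (a)–(d). This proves Theorem 2, and with it Theorem 1. ∎

## References

- [BI87] M. Blum and R. Impagliazzo. Generic oracles and oracle classes. *FOCS*, 1987.
- [C+26] B. Carleton, M. Chavrimootoo, L. Hemaspaandra, D. Narváez, C. Taliancich and M. Welsh. Linked fates: How small of an ambiguity increase can make the difference between equaling and separating from P? arXiv:2606.20399, 2026.
- [For99] L. Fortnow. Relativized worlds with an infinite hierarchy. *Information Processing Letters* 69, 1999.
- [For03] L. Fortnow. Does NP=UP? *Computational Complexity* blog, December 18, 2003. See also "Open Questions", May 5, 2016.
- [For21] L. Fortnow. Worlds to die harder for: Open oracle questions for the 21st century. *SIGACT News* 52, 2021.
- [Hås86] J. Håstad. Almost optimal lower bounds for small depth circuits. *STOC*, 1986.
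- [HH90] J. Hartmanis and L. Hemachandra. Robust machines accept easy sets. *Theoretical Computer Science* 74, 1990.
- [HNOS96] L. Hemaspaandra, A. Naik, M. Ogihara and A. Selman. Computing solutions uniquely collapses the polynomial hierarchy. *SIAM Journal on Computing* 25, 1996.
- [HRZ95] L. Hemaspaandra, A. Ramachandran and M. Zimand. Worlds to die for. *SIGACT News* 26, 1995.
- [Ko89] K. Ko. Relativized polynomial time hierarchies having exactly k levels. *SIAM Journal on Computing* 18, 1989.
- [LR94] K.-J. Lange and P. Rossmanith. Unambiguous polynomial hierarchies and exponential size. *Structure in Complexity Theory*, 1994.
- [Raz95] A. Razborov. Bounded arithmetic and lower bounds in Boolean complexity. *Feasible Mathematics II*, 1995.
- [Sip83] M. Sipser. Borel sets and circuit complexity. *STOC*, 1983.
- [SL96] M.-J. Sheu and T. Long. UP and the low and high hierarchies: A relativized separation. *Mathematical Systems Theory* 29, 1996.
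- [ST07] H. Spakowski and R. Tripathi. On the power of unambiguity in alternating machines. *Theory of Computing Systems* 41, 2007.
- [Tar89] G. Tardos. Query complexity, or why is it difficult to separate $\mathrm{NP}^A\cap\mathrm{coNP}^A$ from $\mathrm P^A$ by random oracles $A$? *Combinatorica* 9, 1989.
- [Val76] L. Valiant. Relative complexity of checking and evaluating. *Information Processing Letters* 5, 1976.
- [Yao85] A. Yao. Separating the polynomial-time hierarchy by oracles. *FOCS*, 1985.
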